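\documentclass[12pt,a4paper,oneside]{amsart}
\usepackage{amsthm,amssymb,enumerate,hyperref}
\usepackage[margin=2.4cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\def\er{\mathbb R}
\def\rn{\er^n}
\def\eps{\varepsilon}
\def\cE{\mathcal E}
\def\cW{\mathcal W}
\def\loc{{\rm loc}}
\def\id{\operatorname{id}}
\def\osc{\operatorname{osc}}
\def\dist{\operatorname{dist}}
\def\inte{\operatorname{int}}
\def\col{\operatorname{col}}
\def\dx{\,dx}
\newcommand{\step}[1]{\par\smallskip\underline{#1}:}

\title[Strong approximation of limits of homeomorphisms]{Strong approximation of weak limits of Sobolev homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

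\begin{document}

\begin{abstract}
Let $n\geq 3$ and $p>n-1$, $p\neq n$. We show that if $f$ is a weak $W^{1,p}$-limit of homeomorphisms and $J_f>0$ a.e., then $f$ is also a strong $W^{1,p}$-limit of homeomorphisms, locally in general and up to the boundary under a Dirichlet condition. For $n=4$ the given homeomorphisms are assumed to be locally bi-Lipschitz. For limits with positive Jacobian, this extends the planar theorems of Iwaniec--Onninen and De Philippis--Pratelli to higher dimensions. The statement is known to fail for $n=3$ and $p=2$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\rn$ be a bounded domain and let $f_k\colon\Omega\to f_k(\Omega)\subset\rn$ be homeomorphisms which converge weakly in $W^{1,p}(\Omega,\rn)$ to a mapping $f$. Such limits appear whenever an elastic energy is minimized among injective deformations, and much is known about their properties. For $p>n-1$ they satisfy the (INV) condition of M\"uller and Spector \cite{MS}. Their orientation was studied in \cite{HO}, their injectivity almost everywhere in \cite{BHM,BHZ}, and the lower semicontinuity of energies in \cite{CDH,DHMo}. Dole\v{z}alov\'a and Molchanova \cite{DM} obtained a.e.-invertibility and a.e.-differentiability for limits of bi-Sobolev homeomorphisms with positive Jacobians.

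A basic question about this class is whether it contains anything besides \textit{strong} limits of homeomorphisms. In the plane it does not, by the theorems of Iwaniec and Onninen \cite{IO} for $p\geq 2$ and of De Philippis and Pratelli \cite{DP} for $1\leq p<2$. On the other hand, Dole\v{z}alov\'a, Hencl, and Mal\'y \cite{DHM} found a weak limit in dimension $n=3$ with $p=2$ which is not a strong limit. The question for $n\geq3$ is Open problem~7 in Hencl's survey \cite{H}, where it is pointed out that the idea of this example works only for $p=n-1$. We know of no earlier positive result for $n\geq 3$. The recent solution of the three-dimensional Ball--Evans problem announced in \cite{OAI} concerns mappings which are themselves homeomorphisms, whereas a weak limit may collapse continua and, for $p<n$, open cavities.

We answer the question affirmatively for $p>n-1$, $p\neq n$, and for limits whose Jacobian $J_f=\det Df$ does not vanish, as is required in Nonlinear Elasticity.

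\begin{thm}\label{thm:main}
Let $n\geq 3$, $n-1<p<\infty$, $p\neq n$, and let $\Omega\subset\rn$ be a bounded domain. Let $f_k\in W^{1,p}(\Omega,\rn)$ be homeomorphisms which converge weakly in $W^{1,p}(\Omega,\rn)$ to $f$, and let $J_f\neq 0$ a.e. If $n=4$, assume also that each $f_k$ is locally bi-Lipschitz.

Then there are a subsequence $\{f_{k_j}\}$ and homeomorphisms $g_j\in W^{1,p}(\Omega,\rn)$ of $\Omega$ onto $f_{k_j}(\Omega)$ such that each $g_j$ equals $f_{k_j}$ outside a compact subset of $\Omega$ and
\[
g_j\to f\quad\text{strongly in }W^{1,p}_{\loc}(\Omega,\rn).
\]
The convergence can be made strong in $W^{1,p}(\Omega,\rn)$ if
\begin{equation}\label{tight}
\inf_{K\subset\Omega\text{ compact}}\ \limsup_{k\to\infty}\int_{\Omega\setminus K}|f_k|^p+|Df_k|^p\dx=0.
\end{equation}
If all $f_k$ are locally bi-Lipschitz, or all have positive Jacobian a.e., then the same holds for $g_j$.
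\end{thm}

No uniform bound on the bi-Lipschitz constants is needed when $n=4$, so weak limits of diffeomorphisms are covered in every dimension. For the Dirichlet problem we obtain the following statement.

\begin{corollary}\label{cor}
Let $n\geq3$, $n-1<p<\infty$, $p\neq n$, let $\Omega\subset\rn$ be a bounded Lipschitz domain, and let $f_0$ be a $C^1$-diffeomorphism defined near $\overline\Omega$. Let $\mathcal A$ be the class of all homeomorphisms in $W^{1,p}(\Omega,\rn)$ of $\overline\Omega$ onto $f_0(\overline\Omega)$ which equal $f_0$ on $\partial\Omega$ (and are bi-Lipschitz, if $n=4$). Then a mapping $f$ with $J_f\neq0$ a.e.\ is a weak $W^{1,p}(\Omega,\rn)$-limit of a sequence in $\mathcal A$ if and only if it is a strong limit of a sequence in $\mathcal A$.

In particular, let $\varphi$ be a positive convex function on $(0,\infty)$ with $\varphi(0+)=\infty$. If $f_k\in\mathcal A$, $J_{f_k}>0$ a.e., and
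\[
\sup_k\int_\Omega|Df_k|^p+\varphi(J_{f_k})\dx<\infty,
\]
then every weak limit of $\{f_k\}$ lies in the strong closure of $\mathcal A$.
\end{corollary}

Both parts of Corollary~\ref{cor} fail for $n=3$ and $p=2$ by \cite[Theorems~1.2 and~1.3]{DHM}, so the bound $p>n-1$ cannot be relaxed to $p\geq n-1$. According to the preprint \cite{OAI}, every $W^{1,p}$-homeomorphism between bounded domains in $\er^3$, $p>2$, is a strong limit of diffeomorphisms onto the same target. If one uses this result, the mappings $g_j$ can be replaced by diffeomorphisms when $n=3$ and the images are bounded. Our proofs do not depend on it.

We do not settle the case $p=n$ (see Remark~\ref{rem:n} for what remains true), limits with $J_f=0$ on a set of positive measure, or convergence up to the boundary when the boundary values may slide. Nor do we claim the convergence of $\int\varphi(J_{g_j})$.

Strong convergence can fail through oscillation or through concentration, and we remove the two separately. Oscillation is removed in Section~\ref{sec:cut} by cutting off a homeomorphism close to the identity in a thin shell, with a linear bound on the energy. As in the torus trick of Kirby and Edwards \cite{EK,K} and its Lipschitz version by Sullivan \cite{S}, we lift the mapping by an immersion and fill the holes by the Schoenflies theorem. We immerse the skeleton of a Whitney decomposition instead of a punctured closed manifold, and we fill the holes by an infinite iteration which needs no regularity of the inverse mapping. A cut-off for planar bi-Lipschitz mappings was constructed by other means in \cite{BK}.

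Concentration is usually removed by truncation \cite{FMP}, which destroys injectivity. In Section~\ref{sec:conc} we do it by a change of variables. For $p>n$ dilation lowers the energy, and we make room for dilating a singular measure by corrugating it in the manner of Nash \cite{N}. This rests on the structure theory of Alberti--Marchese \cite{AM} and De Philippis--Rindler \cite{DR}, which was used in \cite{DeMa} to prescribe the Jacobian on a singular measure. For $n-1<p<n$ we apply the same argument on $(n-1)$-dimensional faces and then extend homogeneously, as in \cite{Be}.

\section{Preliminaries}

We write $\|x\|=\max_i|x_i|$ and $Q_r=[-r,r]^n$. Cubes are closed and parallel to the axes. For a cube $S$ we denote by $\ell(S)$ its side length, by $\lambda S$ the concentric dilated cube, and by $\iota_S$ the mapping $x\mapsto \frac12\ell(S)x+c$ of $Q_1$ onto $S$. The norm $|F|$ of a matrix is the Hilbert--Schmidt norm, $(a\otimes b)z=(b\cdot z)a$, and
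\[
\cE(g,A):=\int_A|Dg|^p.
\]
Throughout, $n\geq3$ and $1<p<\infty$, and $C$ denotes constants which depend only on the dimensions and on $p$. An \textit{embedding} is a continuous injection into $\rn$. We call a mapping \textit{Sobolev} on a set if it belongs to $W^{1,p}$ of the interior of this set.

We paste mappings by means of two standard facts. A continuous mapping which is Sobolev off finitely many hyperplanes is Sobolev. A continuous mapping of an open set which is $L$-Lipschitz on each member of a locally finite closed cover is locally $L$-Lipschitz.

If $p>n-1$ and $g$ is a Sobolev embedding of $B(y,2r)$, then
\begin{equation}\label{osc}
\osc_{B(y,r)}g\leq Cr\bigl(r^{-n}\cE(g,B(y,2r))\bigr)^{1/p}.
\end{equation}
This follows from the Sobolev embedding on spheres, see e.g.\ \cite[Lemma~2.3]{DM}.

\subsection{Embeddings and immersions}
If $G$ is an embedding of a cube $S$, then $G(\inte S)$ is the bounded component of $\rn\setminus G(\partial S)$. Thus $G(S)$ is determined by $G|_{\partial S}$ and lies in the convex hull of $G(\partial S)$. In particular, an embedding remains an embedding with the same image if we replace it on a cube by another embedding with the same boundary values.

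We need three results from topology. The first is the Schoenflies theorem of Brown \cite{Br}, together with its Lipschitz version \cite[Theorem~7.7]{LV}.

\begin{thm}\label{thm:sch}
Let $0<a<b<1$ and let $G$ be an embedding of $\{a\leq\|x\|\leq 1\}$ such that $G(\partial Q_a)$ lies in the bounded and $G(\partial Q_1)$ in the unbounded component of $\rn\setminus G(\partial Q_b)$. Then the restriction of $G$ to $\{b\leq\|x\|\leq1\}$ extends to an embedding of $Q_1$. If $G$ is bi-Lipschitz, the extension can be chosen bi-Lipschitz.
\end{thm}

The second is due to Moise \cite{Mo} for $n=3$ and follows from the work of Sullivan \cite{S} for $n\geq5$, see \cite[Section~4]{TV}. It is the only reason for the additional assumption in dimension four.

\begin{thm}\label{thm:app}
If $n\neq4$ and $r<1$, then every embedding of $Q_1$ is, on $Q_r$, a uniform limit of bi-Lipschitz embeddings of $Q_r$.
\end{thm}

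The third is the relative Smale--Hirsch theorem, see \cite{Hi} and \cite[Section~7.2]{EM}.

\begin{thm}\label{thm:hirsch}
Let $\sigma\subset\rn$ be a $k$-dimensional cube with $1\leq k<n$. Let $\alpha$ be a smooth local diffeomorphism from a neighbourhood in $\rn$ of the relative boundary $\partial\sigma$ into $\rn$, and let $F\colon\sigma\to GL(n)$ be continuous with $F=D\alpha$ on $\partial\sigma$. Then the germ of $\alpha$ along $\partial\sigma$ extends to a smooth local diffeomorphism of a neighbourhood of $\sigma$ such that $D\alpha|_\sigma$ is homotopic to $F$ in $GL(n)$ relative to $\partial\sigma$.
\end{thm}

\subsection{Singular measures}
The next lemma collects what we use from \cite{AM} and \cite{DR}.

\begin{lemma}\label{lem:width}
Let $m$ be a finite Borel measure on $\er^d$, let $K\subset\er^d$ be compact with $|K|=0$, and let $0<\gamma<1$. There are finitely many disjoint compact sets $K_a\subset K$ with $m(K\setminus\bigcup_aK_a)<\gamma$ and unit vectors $\nu_a$ with the following property. For every $a$ and every $\delta>0$ there is $w\in C^\infty(\er^d)$ such that
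\[
|w|\leq\delta\ \text{ and }\ |Dw|\leq2\ \text{ on }\er^d,\qquad |Dw-\nu_a|\leq\gamma\ \text{ on }K_a.
\]
\end{lemma}

\begin{proof}
By \cite[Theorem~1.1]{AM} and \cite[Theorem~1.14]{DR}, the decomposability bundle $V(x)$ of the singular measure $m|_K$ is a proper subspace of $\er^d$ for $m$-a.e.\ $x\in K$. Fix $\alpha\in(0,\pi/2)$ with $\cot\alpha<\gamma$. Choose finitely many unit vectors $\nu_a$ such that each proper subspace meets one of the cones $C_a=\{z:z\cdot\nu_a\geq|z|\cos\alpha\}$ only at the origin. Up to an $m$-null set, $K$ splits into Borel sets on which $V(x)\cap C_a=\{0\}$. By \cite[Lemma~7.5]{AM}, each of them contains a compact $C_a$-null set $K_a$ of almost the same measure. For this set, \cite[Lemma~4.12]{AM} gives a smooth $w$ with $0\leq w\leq\delta$, $0\leq\partial_{\nu_a}w\leq1$, $\partial_{\nu_a}w=1$ on $K_a$, and with derivative at most $\cot\alpha$ along $\nu_a^\perp$.
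\end{proof}

\section{Cut-off of homeomorphisms}\label{sec:cut}

The aim of this section is the following proposition. It is essential that the constants do not depend on $N$.

\begin{prop}\label{prop:cut}
There are an integer $R\geq3$ and $\eps_0>0$, depending only on $n$, with the following property. Let $N>R$ be an integer and let $g$ be a Sobolev embedding of $Q_{N+R}$ with $|g-\id|\leq\eps_0$. Assume that $n\neq4$ or that $g$ is bi-Lipschitz. Then there is a Sobolev embedding $\tilde g$ of $Q_{N+R}$ such that $\tilde g=\id$ on $Q_N$, $\tilde g=g$ outside $Q_{N+2}$, and
\[
\cE(\tilde g,Q_{N+R}\setminus Q_N)\leq C\,\cE(g,Q_{N+R}\setminus Q_{N-R}).
\]
If $g$ is bi-Lipschitz, or if $J_g\neq0$ a.e., then the same holds for $\tilde g$.
\end{prop}

For $l=0,1,2,\dots$ we divide the \textit{layer} $\{N+2^{-l}\leq\|x\|\leq N+2^{1-l}\}$ into dyadic cubes of side $2^{-l}$. Let $\cW_N$ be the family of all these cubes. They tile $Q_{N+2}\setminus Q_N$, and the sides of two cubes which meet differ by a factor of at most two. We first immerse their boundaries so that each of them is enlarged to unit size.

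\begin{lemma}\label{lem:imm}
There are $\kappa\in(0,\frac14)$, $L\geq1$, and an integer $R\geq3$, depending only on $n$, such that for every integer $N\geq1$ there are smooth mappings
\[
\alpha_S\colon\{x:\dist(x,\partial S)<\kappa\ell(S)\}\to S^*:=\{y:\dist(y,S)<R-2\},\qquad S\in\cW_N,
\]
with the following properties.
\begin{enumerate}[\rm(i)]
\item For $x\in\partial S$, the mapping $\ell(S)\alpha_S$ is $L$-bi-Lipschitz on $B(x,\kappa\ell(S))$.
\item If $S\neq S'$ and $x\in S\cap S'$, then $\alpha_S=\alpha_{S'}$ on $B(x,\kappa\min\{\ell(S),\ell(S')\})$. If $x\in S\cap\partial Q_{N+2}$, then $\alpha_S=\id$ on $B(x,\kappa)$.
\item For fixed $N$ there are only finitely many different mappings $\alpha_S\circ\iota_S$.
\end{enumerate}
\end{lemma}

\begin{proof}
\step{Step 1. Cells and their types}
A \textit{cell} of the $l$-th layer is a face of dimension less than $n$ of a cube of this layer which is not contained in the inner boundary of the layer. The relative interiors of the cells are disjoint. The relative boundary of each cell, and the boundary of each $S\in\cW_N$, is a finite union of cells. To a vertex ($0$-dimensional cell) $v$ of the $l$-th layer we attach the affine mapping
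\[
a_v(x):=\lfloor v\rfloor+2^l(x-v),
\]
where the integer part is taken in each coordinate. Note that $a_v=\id$ for $v\in\partial Q_{N+2}$.

Let $Y$ and $Y'$ be nonempty finite unions of cells, possibly for different values of $N$. We say that they have the same \textit{type} if there are a mapping $T(x)=2^jx+b$, $j\in\mathbb Z$, and a vector $c\in\mathbb Z^n$ such that $T$ takes the cells of $Y$ onto the cells of $Y'$ and
\[
a_{Tv}\circ T=a_v+c\quad\text{for all vertices }v\in Y.
\]
The pair $(T,c)$ is then unique. The cells, the sets $\partial S$, and the sets $\partial S\cup\partial S'$ with $S\cap S'\neq\emptyset$ have only finitely many types. Indeed, after rescaling there are finitely many such complexes, the layer numbers of their vertices differ by at most two, and the differences $\lfloor v\rfloor-\lfloor v'\rfloor$ are bounded.

\step{Step 2. Induction on the dimension}
For each cell $\sigma$ we construct a germ $\alpha$ along $\sigma$ of a sense-preserving local diffeomorphism, and a homotopy $H\colon\sigma\times[0,1]\to SL(n)$ from $J_\alpha^{-1/n}D\alpha$ to the constant $I$. These data will extend the data on the cells of $\partial\sigma$, and on cells of the same type they will be related by $\alpha\circ T=\alpha+c$ and $H(Tx,t)=H(x,t)$.

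It suffices to treat one cell of each type and to transport the data by $(T,c)$. This is consistent with the data on the boundary, because $(T,c)$ also relates the boundary cells. If all vertices in $\sigma$ carry the same affine mapping, we take this mapping and the constant homotopy. This includes all vertices and all cells in $\partial Q_{N+2}$.

For any other $\sigma$, the germs along the boundary cells combine to a germ along $\partial\sigma$. The mapping $H$ is prescribed on $(\partial\sigma\times[0,1])\cup(\sigma\times\{1\})$, which is a retract of $\sigma\times[0,1]$, so it has an extension $H'$. We apply Theorem~\ref{thm:hirsch} with $F=\lambda H'(\cdot,0)$, where $\lambda>0$ is a continuous extension of $J_\alpha^{1/n}|_{\partial\sigma}$. For the resulting germ, $J_\alpha^{-1/n}D\alpha$ is homotopic to $H'(\cdot,0)$ relative to $\partial\sigma$. Hence the required $H$ exists.

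\step{Step 3. Uniformity}
For each type of $\partial S$ we choose a representative of the germ along $\partial S$ and transport it to the other cubes of this type. As only finitely many types of $\partial S$ and of $\partial S\cup\partial S'$ occur, (i) and (ii) hold with uniform $\kappa$ and $L$. The images of the mappings $\alpha_S$ have bounded diameters and $\alpha_S(v)=\lfloor v\rfloor$ at the vertices, which gives $R$. For fixed $N$ the vectors $c$ range over a bounded subset of $\mathbb Z^n$, which gives (iii).
\end{proof}

We fix these constants and put $\beta:=\kappa/16$ and $\eps_0:=\beta/(4L)$.

\begin{definition}
The \textit{collar} of a cube $S$ is $\col S:=S\setminus(1-6\beta)S$. An embedding $G$ of $S$ is a \textit{piece} if it is Sobolev on $\col S$ and $|G-\id|\leq\beta\ell(S)/4$ there. We write $e(G):=\cE(G,\col S)$.
\end{definition}

No regularity of a piece is required off the collar. Note that $e(G)>0$.

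\begin{lemma}\label{lem:lift}
Let $N>R$ and let $g$ be an embedding of $Q_{N+R}$ with $|g-\id|\leq\eps_0$ which is Sobolev on $Q_{N+R}\setminus Q_{N-R}$. Then there is an embedding $G$ of $Q_{N+R}$ such that $G=\id$ on $Q_N$, $G=g$ outside $Q_{N+2}$, the restriction $G|_S$ is a piece for every $S\in\cW_N$, and
\begin{equation}\label{sum}
\sum_{S\in\cW_N}e(G|_S)\leq C\,\cE(g,Q_{N+R}\setminus Q_{N-R}).
\end{equation}
On the collars, $G$ is locally conjugate to $g|_{Q_{N+R}\setminus Q_{N-R}}$ by diffeomorphisms. If $g$ is bi-Lipschitz, then $\iota_S^{-1}\circ G\circ\iota_S$, $S\in\cW_N$, form a finite family of bi-Lipschitz mappings of $Q_1$.
\end{lemma}

\begin{proof}
\step{Step 1. Definition of $G$}
Let $S\in\cW_N$, $\ell=\ell(S)$, and let $x\in S$ satisfy $\dist(x,\partial S)\leq\kappa\ell/4$. By Lemma~\ref{lem:imm}(i), $\ell\alpha_S$ is $L$-bi-Lipschitz on $B(x,\kappa\ell/2)$, so the image of this ball under $\alpha_S$ contains $B(\alpha_S(x),\kappa/(2L))$. Also $\alpha_S(x)\in S^*\subset Q_{N+R}\setminus Q_{N-R}$. Therefore there is a unique $G(x)\in B(x,\kappa\ell/2)$ with
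\begin{equation}\label{lift}
\alpha_S(G(x))=g(\alpha_S(x)),\qquad\text{and}\qquad|G(x)-x|\leq L\eps_0\ell=\beta\ell/4.
\end{equation}
Locally $G=\alpha_S^{-1}\circ g\circ\alpha_S$. If $G(x)=G(y)$, then $|x-y|\leq\beta\ell/2$ and $\alpha_S(x)=\alpha_S(y)$, whence $x=y$.

Thus $\iota_S^{-1}\circ G\circ\iota_S$ is an embedding of $\{1-8\beta\leq\|x\|\leq1\}$ which moves points by at most $\beta/2$. Theorem~\ref{thm:sch} with $a=1-8\beta$ and $b=1-6\beta$ extends $G|_{\col S}$ to a piece on $S$. If $g$ is bi-Lipschitz, we choose bi-Lipschitz extensions, and by Lemma~\ref{lem:imm}(iii) finitely many choices suffice. By Lemma~\ref{lem:imm}(ii), the pieces agree on common faces and agree with $g$ on $\partial Q_{N+2}$. We set $G=\id$ on $Q_N$ and $G=g$ outside $Q_{N+2}$.

\step{Step 2. $G$ is an embedding}
Put $A=\inte Q_{N+2}\setminus Q_N$. Each $G(S)$ lies within distance $\beta\ell(S)/4$ of $S$. Hence $G$ is continuous and $G(A)\cap Q_N=\emptyset$. Near any point of $A\cap\partial S$ the mapping $G$ is conjugate to $g$, which is sense-preserving because it is close to the identity. Inside each cube $G$ is injective. So $G$ is a sense-preserving local homeomorphism on the connected set $A$.

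For $y\notin Q_N\cup g(\partial Q_{N+2})$, the number of preimages of $y$ in $A$ is therefore
\[
\deg(G,\inte Q_{N+2},y)=\deg(g,\inte Q_{N+2},y),
\]
which is $1$ for $y\in g(\inte Q_{N+2})$ and $0$ otherwise. It follows that the open set $G(A)$ lies in $g(Q_{N+2})$, hence in $g(\inte Q_{N+2})$, and that $G$ is injective.

\step{Step 3. Energy}
On $\col S$ we have $|DG|\leq L^2|Dg|\circ\alpha_S$. We cover the collar by at most $C$ balls from Lemma~\ref{lem:imm}(i) and change variables to get $e(G|_S)\leq C|S|\,\cE(g,S^*)$. For a given $y$, the cubes $S$ with $y\in S^*$ do not overlap and lie in $B(y,R+\sqrt n)$. Thus $\sum_S|S|\chi_{S^*}\leq C$, and \eqref{sum} follows.
\end{proof}

The next lemma is a Schoenflies theorem for Sobolev embeddings, with a linear estimate.

\begin{lemma}\label{lem:fill}
Let $G$ be a piece on a cube $S$. Assume that $n\neq4$ or that $G$ is bi-Lipschitz. Then there is a Sobolev embedding $\tilde G$ of $S$ with $\tilde G=G$ near $\partial S$ and $\cE(\tilde G,S)\leq Ce(G)$. If $G$ is bi-Lipschitz, so is $\tilde G$. If $J_G\neq0$ a.e.\ on $\col S$, then $J_{\tilde G}\neq0$ a.e.
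\end{lemma}

\begin{proof}
We describe all constructions for $S=Q_1$ and transfer them to other cubes by conjugation with $\iota_S$.

\step{Step 1. Shrinking the image}
Let $\chi$ be $0$ on $[0,1-3\beta]$, $1$ on $[1-2\beta,\infty)$, and affine in between. For $0\leq\tau\leq1$ put
\[
\Phi_\tau(y):=\bigl(\tau+(1-\tau)\chi(\|y\|)\bigr)y .
\]
These mappings are uniformly Lipschitz, and for $\tau>0$ they are bi-Lipschitz homeomorphisms of $\rn$. Let $P=Q_{1-4\beta}$. Since $G(\partial P)\subset Q_{1-3\beta}$, also $G(P)\subset Q_{1-3\beta}$. Hence, with $C_1=C_1(n,p)$,
\begin{equation}\label{shrink}
\Phi_\tau\circ G=\tau G\ \text{ on }P,\qquad \Phi_\tau\circ G=G\ \text{ on }S\setminus Q_{1-\beta},\qquad\cE(\Phi_\tau\circ G,S\setminus P)\leq C_1e(G).
\end{equation}
If $G$ is bi-Lipschitz, we take $\tilde G=\Phi_\tau\circ G$ with small $\tau>0$ and we are done. From now on, let $n\neq4$.

\step{Step 2. The children of a piece}
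Choose $N$ so large that $s:=(1-4\beta)/(N+R)$ satisfies $s(N-R)>1-6\beta$; in particular $s<\beta$. By Theorem~\ref{thm:app} there is a bi-Lipschitz embedding $h$ of $Q_{1-\beta}$ such that
\[
G(P)\subset h(Q_{1-\beta})\qquad\text{and}\qquad|h^{-1}\circ G-\id|\leq\eps_0s\ \text{ on }P.
\]
Indeed, if $h$ is close enough to $G$, the inclusion follows from the stability of the degree, and the inequality from the uniform continuity of $G^{-1}$.

We apply Lemma~\ref{lem:lift}, rescaled by the factor $s$, to $h^{-1}\circ G$ on $P$. We get an embedding $G^\flat$ of $P$, equal to $h^{-1}\circ G$ near $\partial P$, and cubes $S_i\subset P$ of side at most $s$ such that $G_i:=G^\flat|_{S_i}$ are pieces. We call them the \textit{children} of $G$. The number
\[
X:=\cE\Bigl(G^\flat,P\setminus\bigcup_iS_i\Bigr)+2C_1\sum_ie(G_i)
\]
is finite. We have no bound for it, but we can choose $\tau\in(0,1]$ so small that $b:=\tau h$ satisfies
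\begin{equation}\label{tau}
\operatorname{Lip}b\leq1\qquad\text{and}\qquad(\operatorname{Lip}b)^pX\leq C_1e(G).
\end{equation}
Note that $b\circ G^\flat=\Phi_\tau\circ G$ near $\partial P$. We fix such choices for $G$, for its children, for their children, and so on.

\step{Step 3. Iteration}
For $G$ and all its descendants simultaneously we define $T_0G:=G$ and
\[
T_{l+1}G:=\begin{cases}
\Phi_\tau\circ G&\text{on }S\setminus P,\\
b\circ G^\flat&\text{on }P\setminus\bigcup_iS_i,\\
b\circ T_lG_i&\text{on }S_i.
\end{cases}
\]
We define $\bar T_lG$ by the same recursion, starting from $\bar T_0G:=\Phi_0\circ G$. We claim:
\begin{enumerate}[\rm(a)]
\item $T_lG$ is an embedding onto $G(S)$, the mapping $\bar T_lG\colon S\to G(S)$ is continuous, and both equal $G$ on $S\setminus Q_{1-\beta}$;
\item $\bar T_lG$ is Sobolev and $\cE(\bar T_lG,S)\leq2C_1e(G)$.
\end{enumerate}
For $l=0$ this follows from \eqref{shrink}; the inclusion $\Phi_0(G(S))\subset G(S)$ holds because $\Phi_\tau(G(S))=G(S)$ for all $\tau>0$. Assume (a) and (b) for the children. If we replace every $G_i$ by $T_lG_i$ or by $\bar T_lG_i$, the mapping $G^\flat$ stays continuous, since the diameters of the sets $G_i(S_i)$ tend to zero. In the first case it stays a bijection onto $G^\flat(P)$. In the second case it becomes a Sobolev mapping into $G^\flat(P)$ with energy at most $X$. Now \eqref{shrink} and \eqref{tau} give (a) and (b) for $l+1$.

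Let $S'$ be a cube of the $l$-th generation. On $S'$ the mapping $T_lG$ is a piece followed by $l$ mappings which are $1$-Lipschitz. So both $S'$ and $T_lG(S')$ have diameter at most $C2^{-l}$. For $j\geq l$, the mappings $T_jG$ and $\bar T_jG$ agree with $T_lG$ outside the cubes of the $l$-th generation. Moreover $T_jG(S')=T_lG(S')$ and $\bar T_jG(S')\subset T_lG(S')$. Consequently $T_lG$ and $\bar T_lG$ converge uniformly to the same mapping $\tilde G$, and $(T_lG)^{-1}$ converge uniformly on $G(S)$. Thus $\tilde G$ is an embedding. By (b) and weak compactness, it is Sobolev and $\cE(\tilde G,S)\leq2C_1e(G)$.

Finally, the cubes of the $l$-th generation have total measure at most $(1-4\beta)^{nl}|S|$. Hence near almost every point $\tilde G$ is either bi-Lipschitz or is obtained from $G|_{\col S}$ by composing on both sides with bi-Lipschitz mappings. This proves the claim about the Jacobian.
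\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cut}]
We take $G$ from Lemma~\ref{lem:lift} and replace each piece $G|_S$ by the embedding from Lemma~\ref{lem:fill}. The sets $G(S)$ do not change and their diameters tend to zero, so the result $\tilde g$ is an embedding. By \eqref{sum} it is Sobolev and satisfies the energy estimate. The claim about the Jacobian follows from the two lemmas.

If $g$ is bi-Lipschitz, we treat equal rescaled pieces equally. Then $\tilde g$ is bi-Lipschitz on the cubes $S\in\cW_N$ with a common constant. Hence $\tilde g$ and $\tilde g^{-1}$ are locally Lipschitz with a uniform constant off $\partial Q_N$, and by continuity also across $\partial Q_N$.
\end{proof}

\section{Removing concentration}\label{sec:conc}

Injectivity plays no role in this section. Let $U\subset\er^d$ be open. We call $\psi=\id+\xi$ a \textit{$\delta$-elementary} mapping of $U$ if $\xi\in C_c^\infty(U,\er^d)$, $|\xi|\leq\delta$, and $|D\xi|\leq\frac12$. It is a diffeomorphism of $U$ onto itself, and
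\begin{equation}\label{cov}
\cE(u\circ\psi^{-1},\psi(A))=\int_A|Du\,(D\psi)^{-1}|^pJ_\psi\dx .
\end{equation}

\begin{lemma}\label{lem:step}
Let $2\leq d<p$. There is $\theta=\theta(d,p)\in(0,1)$ with the following property. Let $m$ be a finite Borel measure on $\er^d$, $K$ a compact set with $|K|=0$, $W\supset K$ an open set, and $\delta>0$. Then there are $\delta$-elementary mappings $\psi^1,\dots,\psi^d$ of $W$ and a compact set $K'\subset K$ with $m(K\setminus K')<\delta$ such that
\begin{equation}\label{gain}
\frac1d\sum_{i=1}^d|F\,(D\psi^i(x))^{-1}|^pJ_{\psi^i}(x)\leq\theta|F|^p\qquad\text{for }x\in K',\ F\in\er^{n\times d}.
\end{equation}
\end{lemma}

\begin{proof}
\step{Step 1. Stretching lowers the energy on average}
For small $t>0$ let $s=\sqrt{1+t^2}$ and $\Lambda_i=I+(s-1)e_i\otimes e_i$. Since $|F\Lambda_i^{-1}|^2=|F|^2-(1-s^{-2})|Fe_i|^2$, we have, uniformly for $|F|=1$,
\[
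\frac1d\sum_{i=1}^d|F\Lambda_i^{-1}|^p\det\Lambda_i=1-\frac{t^2}2\Bigl(\frac pd-1\Bigr)+O(t^4).
\]
The left side does not change if each $\Lambda_i$ is multiplied from the left by a rotation. We fix a sufficiently small $t=t(d,p)$ and put $\theta=1-\frac{t^2}4(\frac pd-1)$. It is now enough to find, for each $i$, a $\delta$-elementary mapping whose derivative is as close to $SO(d)\Lambda_i$ as we wish on a compact subset of $K$ of nearly full $m$-measure. We write $e=e_i$ and $\Lambda=\Lambda_i$.

\step{Step 2. Two matrices}
Take $K_a$ and $\nu_a$ from Lemma~\ref{lem:width} with a small $\gamma$. The sets $K_a$ have disjoint neighbourhoods $W_a\subset W$, so we may treat them one at a time. Let $\nu=\nu_a$. For $z\perp\nu$ we have
\[
|z\pm t(e\cdot z)\nu|^2=|z|^2+t^2(e\cdot z)^2=|\Lambda z|^2.
\]
Hence there are $O^\pm\in SO(d)$ such that $O^\pm\Lambda=I\pm t\,\nu\otimes e$ on $\nu^\perp$. These rotations move the unit vectors of the hyperplane $\Lambda(\nu^\perp)$ by at most $Ct$, so $|O^\pm-I|\leq Ct$. Therefore
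\begin{equation}\label{matrices}
O^\pm\Lambda=I\pm t\,\nu\otimes e+c^\pm\otimes\nu\qquad\text{with }|c^\pm|\leq Ct.
\end{equation}

\step{Step 3. Corrugation}
Let $\zeta$ be a smooth $1$-periodic function with $|\zeta'|\leq1$ and with $|\zeta'|=1$ outside a set of measure $\gamma$ in each period. Let $\chi\in C_c^\infty(W_a,[0,1])$ equal $1$ near $K_a$, and let $q$ be large. By Fubini's theorem there is $y\in[0,1]$ such that the disjoint compact sets
\[
K^\pm:=\{x\in K_a:\zeta'(q\,e\cdot x+y)=\pm1\}
\]
satisfy $m(K^+\cup K^-)\geq(1-\gamma)m(K_a)$. Choose $c\in C_c^\infty(W_a,\er^d)$ with $|c|\leq Ct$ and $c=c^\pm$ near $K^\pm$. Only now choose $w$ from Lemma~\ref{lem:width}, so small that $|wc|\leq\delta/2$ and $|w|\,|Dc|\leq t$. Put
\[
\xi(x):=\frac tq\,\chi(x)\,\zeta(q\,e\cdot x+y)\,\nu+w(x)c(x).
\]
If $q$ was large enough, then $|\xi|\leq\delta$ and $|D\xi|\leq Ct\leq\frac12$. On $K^\pm$ we have $D\xi=\pm t\,\nu\otimes e+c^\pm\otimes Dw$, so $|I+D\xi-O^\pm\Lambda|\leq Ct\gamma$ by \eqref{matrices}. Since $\gamma$ is arbitrary, the proof is complete.
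\end{proof}

\begin{lemma}\label{lem:dilute}
Let $2\leq d<p$ and let $U\subset\er^d$ be bounded and open. Let $u_k\in W^{1,p}(U,\rn)$, and let $|Du_k|^p\dx$ converge weakly* on $\overline U$ to a measure $m$. Let $K\subset U$ be compact with $|K|=0$, let $\eps>0$, and let $M\in\mathbb N$ satisfy $\theta^Mm(K)<\eps$. Then for every $\delta>0$ there is a composition $\psi$ of $M$ $\delta$-elementary mappings of $U$ such that
\[
\liminf_{k\to\infty}\cE(u_k\circ\psi^{-1},U)<m(\overline U\setminus K)+\eps.
\]
\end{lemma}

\begin{proof}
Let $0<\gamma<\delta$. Choose an open set $W$ with $K\subset W\subset U$ and $m(W\setminus K)<\gamma$, and apply Lemma~\ref{lem:step} with $\gamma$ in place of $\delta$. Along a subsequence, the measures $|Du_k(D\psi^i)^{-1}|^pJ_{\psi^i}\dx$ converge to measures $m^i$. We have $m^i\leq Cm$, and $m^i=m$ outside $W$. Moreover $\frac1d\sum_im^i\leq\omega m$, where the continuous function $\omega(x)$ is the maximum of the left side of \eqref{gain} over $|F|=1$. Hence for some $i$
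\[
m^i(K)\leq\theta m(K)+C\gamma\qquad\text{and}\qquad m^i(\overline U\setminus K)\leq m(\overline U\setminus K)+C\gamma.
\]
By \eqref{cov}, the measures $|D(u_k\circ(\psi^i)^{-1})|^p\dx$ converge to the image of $m^i$ under $\psi^i$. We repeat the argument with this sequence and the compact null set $\psi^i(K)$. After $M$ steps the limit measure has total mass at most $m(\overline U\setminus K)+\theta^Mm(K)+CM\gamma$. It remains to take $\gamma$ small.
\end{proof}

\begin{prop}\label{prop:conc}
Let $p>n-1$, $p\neq n$. Let $\{f_k\}$ be bounded in $W^{1,p}(\Omega,\rn)$, and let $|Df_k|^p\dx$ converge weakly* in $\Omega$ to a measure $\mu$. Let $K\subset\Omega$ be compact with $|K|=0$, and let $\eps>0$. Then there is an open set $V\Subset\Omega$ with
\[
|\partial V|=0,\qquad\mu(K\setminus V)=0,\qquad\mu(V\setminus K)<\eps,
\]
and for infinitely many $k$ there is a bi-Lipschitz homeomorphism $\phi_k$ of $\rn$ such that $\phi_k=\id$ outside $V$ and $\cE(f_k\circ\phi_k,V)<\eps$.
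\end{prop}

\begin{proof}
If $p>n$, let $V\Subset\Omega$ be a finite union of open balls which covers $K$ and satisfies $\mu(\overline V\setminus K)<\eps/2$. Along a subsequence, the restrictions of $|Df_k|^p\dx$ to $V$ converge on $\overline V$ to a measure $m\leq\mu$, and Lemma~\ref{lem:dilute} gives the result. Let now $n-1<p<n$.

\step{Step 1. Choice of a grid}
Let $\eps'>0$ and choose $\eta\in(0,\frac12)$ with $(1-(1-\eta)^n)\mu(K)<\eps'$. Take a neighbourhood $W\Subset\Omega$ of $K$ with $\mu(W\setminus K)<\eta\eps'$, and a grid of cubes $Q$ of diameter less than $\dist(K,\partial W)$. Let $Z$ be the closed null set formed by the boundaries of the cubes and by the segments which join the centre of each cube to the points of its $(n-2)$-dimensional faces. Averaging over translations of the grid, we can arrange that
\[
\mu(Z\cap\Omega)=0\qquad\text{and}\qquad\mu\Bigl(K\setminus\bigcup_Q\inte(1-\eta)Q\Bigr)<\eps'.
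\]
Let $V$ be the union of the interiors of the cubes which meet $K$. Choose a compact set $K'\subset K\setminus Z$ with $\mu(\overline V\setminus K')<\eta\eps'$, and for these cubes choose numbers $a_Q>\mu(Q\setminus K')$ with $\sum_Qa_Q<\eta\eps'$.

We show that for each of these cubes, any subsequence has a further subsequence for which there are bi-Lipschitz homeomorphisms $\phi_k$ of $Q$, equal to the identity near $\partial Q$, with
\begin{equation}\label{cube}
\cE(f_k\circ\phi_k,Q)\leq\mu\bigl(Q\setminus\inte(1-\eta)Q\bigr)+Ca_Q/\eta.
\end{equation}
Summing over the cubes then gives $\cE(f_k\circ\phi_k,V)\leq C\eps'$, which proves the proposition. By scaling we may assume that $Q=Q_1$. We write $a=a_Q$ and fix $b>\sup_k\cE(f_k,Q)$.

\step{Step 2. Choice of a slice}
Let $\Sigma=\partial Q_1$ and $u_k^r(z)=f_k(rz)$ for $z\in\Sigma$. Derivatives on $\Sigma$ are tangential, and integrals are taken with respect to $\mathcal H^{n-1}$. Since $\mu(Q\setminus K')<a$, there are numbers $\rho_k\to0$ such that $W_k=\{x:\dist(x,K')<\rho_k\}$ satisfies $\cE(f_k,Q\setminus W_k)<a$ for large $k$. For these $k$ the functions
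\[
I_k(r):=\frac1a\,\cE(u_k^r,\Sigma\setminus r^{-1}W_k)+\frac1b\,\cE(u_k^r,\Sigma)
\]
satisfy $\int_{1-\eta}^1I_k\,dr\leq C$. By Fatou's lemma there are $r\in(1-\eta,1)$ and a subsequence along which $I_k(r)\leq C/\eta$. We can also require three properties which hold for a.e.\ $r$:
\begin{itemize}
\item the set $K'':=\Sigma\cap r^{-1}K'$ is $\mathcal H^{n-1}$-null;
\item $u_k:=u_k^r\in W^{1,p}(\Sigma,\rn)$ for all $k$;
\item $\frac1t\int_{r-t}^r\|Du_k^\rho-Du_k\|_{L^p(\Sigma)}^p\,d\rho\to0$ as $t\to0+$, for all $k$.
\end{itemize}
Along a further subsequence, the measures $|Du_k|^p\,d\mathcal H^{n-1}$ converge on each closed face of $\Sigma$. Since $\rho_k\to0$, the total mass of the limits outside $K''$ is at most $Ca/\eta$. The compact set $K''$ lies in the union of the open faces, because $K'\cap Z=\emptyset$.

As $p>n-1$, we can apply Lemma~\ref{lem:dilute} to the open faces one after another. We obtain a number $M$ with the following property. For every $\delta>0$ there are mappings $\id+\xi_1,\dots,\id+\xi_M$ of $\Sigma$, $\delta$-elementary on each open face, whose composition $\psi$ satisfies
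\begin{equation}\label{slice}
\cE(u_k\circ\psi^{-1},\Sigma)\leq Ca/\eta\qquad\text{along a subsequence.}
\end{equation}

\step{Step 3. Homogeneous extension}
Let $\delta,\lambda,t\in(0,\frac14)$. Let $\chi$ be $1$ on $[0,r-\delta]$, $0$ on $[r,1]$, and affine in between. Since $|\chi'|\,|\xi_l|\leq1$, each of the mappings
\[
\rho z\mapsto\rho\bigl(z+\chi(\rho)\xi_l(z)\bigr),\qquad 0\leq\rho\leq1,\ z\in\Sigma,
\]
is a $C$-bi-Lipschitz homeomorphism of $Q_1$. Their composition $\Psi$ preserves $\|x\|$, equals the identity outside $Q_r$, and satisfies $\Psi(\rho z)=\rho\psi(z)$ for $\rho\leq r-\delta$. Its bi-Lipschitz constant depends on $M$ but not on $\delta$.

Let $H(\rho z)=h(\rho)z$, where $h(0)=0$, $h(\lambda)=r-t$, $h(\rho)=\rho$ for $\rho\geq r$, and $h$ is affine on $[0,\lambda]$ and on $[\lambda,r]$. We put $\phi_k=H\circ\Psi^{-1}$, where $t$ will depend on $k$. By scaling,
\[
\cE(f_k\circ\phi_k,Q_\lambda)\leq C_M\lambda^{n-p}b.
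\]
On $Q_r\setminus Q_\lambda$ we have $f_k(H(\rho z))=u_k^{h(\rho)}(z)$. Let $\hat u_k(\rho z):=u_k(z)$. For fixed $k$ and $t\to0$,
\[
D(f_k\circ H)\to D\hat u_k\quad\text{in }L^p(Q_r\setminus Q_\lambda).
\]
Indeed, the derivatives in $z$ converge by the choice of $r$, and the $p$-th power of the derivative in $\rho$ has integral $O(t^{p-1})$. Thus $\cE(f_k\circ\phi_k,Q_r\setminus Q_\lambda)\to\cE(\hat u_k\circ\Psi^{-1},Q_r\setminus Q_\lambda)$. By \eqref{slice} and $\cE(u_k,\Sigma)\leq Cb/\eta$, this limit is at most
\[
C\,\cE(u_k\circ\psi^{-1},\Sigma)\int_0^1\rho^{n-1-p}\,d\rho+C_M\delta\,\cE(u_k,\Sigma)\leq\frac{Ca+C_M\delta b}\eta .
\]
We first choose $\delta$ and $\lambda$ so that $C_M(\delta+\lambda^{n-p})b<a$, then $\psi$ and the subsequence, and finally $t=t_k$. This gives $\cE(f_k\circ\phi_k,Q_r)\leq Ca/\eta$. Outside $Q_r$ we have $\phi_k=\id$, and $\cE(f_k,Q_1\setminus Q_r)\leq\mu(Q_1\setminus\inte Q_{1-\eta})+a$ for large $k$. Hence \eqref{cube} holds.
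\end{proof}

\section{Proofs of Theorem \ref{thm:main} and Corollary \ref{cor}}

Let $f_k$ and $f$ be as in Theorem~\ref{thm:main}. We pass to a subsequence such that $|Df_k|^p\dx$ converges weakly* in $\Omega$ to
\[
\mu=\vartheta\dx+\mu^s,
\]
where $\mu^s$ is singular. By lower semicontinuity, $|Df|^p\dx\leq\mu$. The following lemma holds also for $p=n$.

\begin{lemma}\label{lem:good}
For a.e.\ $x_0\in\Omega$ and every $\eps>0$, each sufficiently small cube $Q$ centred at $x_0$ has the following property. For all large $k$ there is a Sobolev embedding $g_k$ of $Q$ such that $g_k=f_k$ near $\partial Q$ and
\[
\int_Q|Dg_k-Df|^p\dx\leq\eps|Q|.
\]
If $f_k$ is locally bi-Lipschitz, or if $J_{f_k}\neq0$ a.e., then the same holds for $g_k$.
\end{lemma}

\begin{proof}
Let $A=Df(x_0)$ be invertible, and put
\[
v_{k,r}(x)=A^{-1}\frac{f_k(x_0+rx)-f(x_0)}r,\qquad v_r(x)=A^{-1}\frac{f(x_0+rx)-f(x_0)}r.
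\]
For a.e.\ $x_0$ we have, as $r\to0$, that $v_r\to\id$ in $W^{1,p}_{\loc}(\rn,\rn)$ and that $r^{-n}\mu(x_0+rB)\to\vartheta(x_0)|B|$ for every compact set $B$. With $\Theta=|A^{-1}|^p(\vartheta(x_0)+1)$ it follows that
\begin{equation}\label{density}
\limsup_{r\to0}\,\limsup_{k\to\infty}\cE(v_{k,r},B)<\Theta|B|\qquad\text{for compact $B$ with }|B|>0.
\end{equation}

Fix $N>R$ and $\eta>0$, and cover $Q_{N+R}$ by finitely many balls of radius $\eta$. Let $r$ be small and then $k$ large. By \eqref{osc} and \eqref{density}, the oscillation of $v_{k,r}$ on each of the balls is at most $C\Theta^{1/p}\eta$. Since $v_{k,r}\to v_r$ in $L^1_{\loc}$ as $k\to\infty$, the mean value of $|v_{k,r}-\id|$ on each ball is less than $\eta$. So, if $\eta$ was small enough, $|v_{k,r}-\id|\leq\eps_0$ on $Q_{N+R}$.

Let $\tilde g$ be the cut-off of $v_{k,r}$ from Proposition~\ref{prop:cut}. Using \eqref{density} once more, we get
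\[
\int_{Q_{N+R}}|D\tilde g-I|^p\dx\leq C(1+\Theta)|Q_{N+R}\setminus Q_{N-R}|\leq\frac{C(1+\Theta)}N|Q_{N+R}|.
\]
We put $g_k(x_0+rx)=f(x_0)+rA\tilde g(x)$ on the cube $Q=x_0+rQ_{N+R}$. As $Dv_r\to I$ in $L^p(Q_{N+R})$, the lemma follows if $N$ is chosen large in terms of $\eps$, $A$, and $\Theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\step{Step 1. The case \eqref{tight}}
Under this assumption, $\limsup_k\cE(f_k,F)\leq\mu(F)$ for every relatively closed $F\subset\Omega$, and $f_k\to f$ in $L^p(\Omega,\rn)$.

Let $\eps>0$. Choose a compact set $K\subset\Omega$ with $|K|=0$ and $\mu^s(\Omega\setminus K)<\eps$, and take $V$ and $\phi_k$ from Proposition~\ref{prop:conc}. Then $\mu^s(\Omega\setminus V)<\eps$ and $\cE(f,V)\leq\mu(V\setminus K)<\eps$. Since $|\partial V|=0$, the Vitali covering theorem gives finitely many disjoint cubes $Q^i\subset\Omega\setminus\overline V$ as in Lemma~\ref{lem:good} such that
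\[
F:=\Omega\setminus\Bigl(V\cup\bigcup_i\inte Q^i\Bigr)\qquad\text{satisfies}\qquad\int_F(1+\vartheta)\dx<\eps.
\]
In particular, $\mu(F)<2\eps$. For large $k$ for which $\phi_k$ is defined, let $g_k$ be $f_k\circ\phi_k$ on $V$, the embedding from Lemma~\ref{lem:good} on each $Q^i$, and $f_k$ on $F$. Then $g_k$ is a Sobolev homeomorphism of $\Omega$ onto $f_k(\Omega)$ which equals $f_k$ outside a compact set. Estimating separately on $V$, on the cubes, and on $F$, we obtain
\[
\limsup_k\int_\Omega|Dg_k-Df|^p\dx\leq2^p\eps+\eps|\Omega|+2^{p+1}\eps .
\]

Taking $\eps=1/j$, we find indices $k_1<k_2<\dots$ and corresponding modifications of $f_{k_j}$, now denoted by $g_j$, with $Dg_j\to Df$ in $L^p$. The differences $g_j-f_{k_j}$ belong to $W_0^{1,p}(\Omega,\rn)$ and their gradients tend weakly to zero. So they tend to zero in $L^p$, and $g_j\to f$ in $W^{1,p}(\Omega,\rn)$.

\step{Step 2. The general case}
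Exhaust $\Omega$ by domains $U_j\Subset\Omega$ with $\mu(\partial U_j)=0$. Then \eqref{tight} holds on each $U_j$. By Step~1 we can modify some $f_{k_j}$, with $k_j>k_{j-1}$, on a compact subset of $U_j$ so that the result $g_j$ satisfies $\|g_j-f\|_{W^{1,p}(U_j)}<1/j$.

\step{Step 3. Additional properties}
All modifications preserve the local bi-Lipschitz property and the condition that the Jacobian is nonzero a.e. For $p>n-1$, a Sobolev homeomorphism of a domain is differentiable a.e.\ by \eqref{osc} and the Stepanov theorem, so its Jacobian does not change sign. As $g_j=f_{k_j}$ near $\partial\Omega$, the condition $J_{f_{k_j}}>0$ a.e.\ implies $J_{g_j}>0$ a.e.
\end{proof}

\begin{remark}\label{rem:n}
The assumption $p\neq n$ was used only in Proposition~\ref{prop:conc}. If $p=n$ and \eqref{tight} holds, Step~1 with $V=\emptyset$ gives homeomorphisms $g_j$, bounded in $W^{1,n}$, such that $Dg_j\to Df$ in measure and
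\[
\limsup_{j\to\infty}\int_\Omega|Dg_j-Df|^n\dx\leq2^n\mu^s(\Omega).
\]
Thus $g_j\to f$ in $W^{1,q}$ for every $q<n$, and also in $W^{1,n}$ if $\mu^s=0$.
\end{remark}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $f_k\in\mathcal A$ converge weakly to $f$ with $J_f\neq0$ a.e. Composition from the left with $f_0$ or $f_0^{-1}$ preserves both weak and strong convergence, so we may assume that $f_0=\id$. We extend $f_k$ and $f$ by the identity to $\rn$.

Since $\Omega$ is Lipschitz, there is a smooth compactly supported vector field whose flow $\Gamma_t$ maps $\overline\Omega$ into $\Omega$ for $t>0$. The homeomorphisms $\Gamma_t\circ f_k\circ\Gamma_t^{-1}$ equal the identity outside the compact set $\Gamma_t(\overline\Omega)\subset\Omega$, so they satisfy \eqref{tight}. They converge weakly to $f^t:=\Gamma_t\circ f\circ\Gamma_t^{-1}$, whose Jacobian is nonzero a.e. By Theorem~\ref{thm:main}, $f^t$ lies in the strong closure of $\mathcal A$. As $f^t\to f$ in $W^{1,p}(\Omega,\rn)$ for $t\to0$, so does $f$. The converse implication is trivial.

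Under the assumptions of the second part, every weak limit satisfies $J_f\neq0$ a.e.\ by \cite[Lemma~2.3]{DHMo}, so the first part applies.
\end{proof}

\end{document}
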